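\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Limiting water waves with discontinuous vorticity]{Existence of limiting water waves with arbitrary bounded, possibly discontinuous, vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
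We prove that for every bounded measurable vorticity function, and in particular for every step function, there is a continuum of periodic gravity water waves joining a laminar flow to a limiting wave. The limiting wave has a corner of $120^\circ$ at each crest, or its surface touches itself above each trough. No sign, size or spectral condition is imposed on the vorticity, and critical layers and overhanging profiles are allowed. For suitable step functions the continuum passes through a wave in which the interface between the regions of constant vorticity has right-angled corners. The proof combines estimates that depend only on the supremum of the vorticity with a degree argument in which the vorticity is deformed to zero.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

This paper is about the limiting forms of periodic gravity waves on a sheared current. The vorticity function of the current is only assumed to be bounded and measurable. The main example is a step function, the usual model for a wind-drift layer or a bottom current. Small capillary-gravity waves on such currents were constructed by Martin and Matioc \cite{MM14}, who later obtained small gravity waves with discontinuous vorticity and stagnation points \cite{MM16}. We ask how far such waves can grow when gravity is the only restoring force, and what stops them.

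Without vorticity the answer is classical. The waves grow until the crest becomes a stagnation point \cite{To}, and the surface then has the corner of $120^\circ$ predicted by Stokes \cite{AFT,Pl}. For rotational flows, Constantin and Strauss constructed global continua, first for regular and then for bounded vorticity functions \cite{CS04,CS11}. These continua exist as long as the fluid is everywhere slower than the wave. The computations of Ko and Strauss \cite{KS} show that this property can be lost at the bed or inside the fluid, while the surface is still regular. Extreme waves were obtained for unidirectional flows, under sign conditions on the vorticity, in \cite{Va,KL}. The analysis of their crests in \cite{Va,VW} leaves a horizontal tangent as an alternative to the corner.

To go past interior stagnation one has to admit critical layers and overhanging profiles. For constant vorticity this was done by Constantin, Strauss and V\u arv\u aruc\u a \cite{CSV16,CSV21}, who conjectured that their curves end at a wave with a Stokes corner or at a wave whose surface touches itself. Touching waves were constructed in \cite{HW}, and a curve ending at one was validated by computer in \cite{CH}. Wahl\'en and Weber \cite{WW} constructed global curves for general, sufficiently regular vorticity functions. Their theorem leaves many alternatives open, among them a closed loop, unbounded parameters, degeneration of the conformal map and contact with the bed. Closed loops have been reported for two layers of constant vorticity \cite{FMW}. For discontinuous vorticity there is a further obstacle, because the interfaces between the layers may become singular. Between rigid walls, the global curves of \cite{DMSW} stop when this happens, and the computations there show corners forming.

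We prove that, for every bounded vorticity function, some continuum of waves survives all of these events and reaches a wave with a Stokes corner or a touching wave (Theorem \ref{MT}). In particular, waves with a Stokes corner exist for all nonnegative and for all sufficiently small vorticity functions, however rough (Corollary \ref{MC}). We also prove that, for certain step functions, the continuum does pass through a wave whose vorticity interface has corners (Theorem \ref{MT2}).

We do not study the dispersion relation of the given current. Instead we show that the smooth monotone waves with vorticity bounded by a given constant form a relatively compact set, even as they approach stagnation. A fixed point index that counts these waves is then independent of the vorticity function, and we compute it for irrotational flow. Compactness rests on two facts. Monotone waves satisfy a stability inequality, which keeps the surface from flattening near the stagnation level. In addition, the weight of a portion of fluid must be carried by the stress on its boundary, which prevents thin necks.

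Several tools are borrowed. The use of the pressure in maximum principles goes back to Spielvogel \cite{Sp}, and the equation for the direction of the flow is used in \cite{HN}. The identity in Lemma \ref{L:corner} is a form of the monotonicity formula of \cite{VW}. A different reformulation as identity plus compact appears in \cite{WW}. The logarithmic mechanism behind Theorem \ref{MT2} is known for vortex patches \cite{Ov} and for the unstable obstacle problem \cite{ASW}.

Section \ref{S2} contains the model and the results. We derive a priori bounds in Section \ref{S3} and compactness in Section \ref{S4}. The index is computed in Section \ref{S5}, and the proofs are completed in Section \ref{S6}.

\section{The mathematical model and the main result}\label{S2}

\paragraph{\bf The mathematical model}
We work in the frame of the wave and scale the wavelength to $2\pi$. The fluid has unit density and fills a domain $\Omega$ between the bed $y=0$ and the free surface $S$. Its relative velocity is $(\psi_y,-\psi_x)$, where
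\begin{equation}\label{P}
\left\{\begin{array}{rcll}
\Delta\psi&=&\gamma(-\psi)&\text{in }\Omega,\\
|\nabla\psi|^2+2gy&=&Q&\text{on }S,\\
\psi&=&0&\text{on }S,\\
\psi&=&m&\text{on }y=0.
\end{array}\right.
\end{equation}
The gravity $g>0$ and the vorticity function $\gamma\in L^\infty(\R)$ are given, while $Q$ and $m$ are unknown constants. With $\Gamma(p):=\int_0^p\gamma$, the pressure relative to the atmosphere is
\begin{equation}\label{Pr}
P=\tfrac12Q-\tfrac12|\nabla\psi|^2-\Gamma(-\psi)-gy .
\end{equation}
The steady Euler equations are then equivalent to $(\Delta\psi-\gamma(-\psi))\nabla\psi=0$. We therefore require the first equation of \eqref{P} almost everywhere in the set where $\nabla\psi\ne0$.

As in \cite{CSV16,WW}, we fix the conformal mean depth $h>0$ and parametrize $\Omega$ over the strip $\Sigma:=\{\zeta=\xi+i\tau:-h<\tau<0\}$. A \emph{wave} is a triple $W=(Q,Z,\psi)$ with the following properties, where $X(\xi)+iY(\xi):=Z(\xi)$ for $\xi\in\R$.
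\begin{itemize}
\item[(W1)] $Z$ is continuous on $\ov\Sigma$, holomorphic and injective in $\Sigma$, and real on $\tau=-h$. It satisfies $Z(\zeta+2\pi)=Z(\zeta)+2\pi$ and $Z(-\ov\zeta)=-\ov{Z(\zeta)}$. The function $Y$ is positive and nonincreasing on $[0,\pi]$. We set $\Omega:=Z(\Sigma)$ and $S:=Z(\R)$.
\item[(W2)] $\psi$ is even and $2\pi$-periodic in $x$, and belongs to $W^{2,r}_{\rm loc}(\Omega)$ for all $r<\infty$. The functions $\Psi:=\psi\circ Z$ and $(\nabla\psi)\circ Z$ are continuous on $\ov\Sigma$, and \eqref{P} holds. Moreover, $\psi_x\le0$ in $D:=\Omega\cap\{0<x<\pi\}$.
\item[(W3)] The surface speed $q:=(Q-2gY)^{1/2}$ is positive on $\R\setminus2\pi\Z$. Near each point where $q>0$, the maps $Z$ and $\Psi$ are $C^1$ up to the boundary, $Z'\neq0$, and $\Psi_\tau<0$.
\end{itemize}
The sign of $\Psi_\tau$ is a normalization, since $\psi$ may be replaced by $-\psi$ and $\gamma(p)$ by $-\gamma(-p)$. We write
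\[
y_c:=Y(0),\qquad y_t:=Y(\pi),\qquad y_*:=Q/2g,\qquad \theta:=-\arg Z'\ \text{ on }\R .
\]
These are the heights of the crest, the trough and the stagnation level, and the angle at which the surface descends. A wave is \emph{extreme} if $q(0)=0$, \emph{touching} if $Z$ is not injective on $\R$, and \emph{limiting} if it is extreme or touching. It is \emph{laminar} if $Z=\zeta+ih$ and $\psi_x\equiv0$. Convergence of waves means convergence of $Q$ and uniform convergence of $Z$ and $\Psi$.

\medskip
\paragraph{\bf The main result}

\begin{thm}\label{MT}
Let $g,h>0$ and $\gamma\in L^\infty(\R)$. There is a compact connected set $\cC$ of waves with the following properties.
\begin{itemize}
\item[(i)] $\cC$ contains a laminar flow and a limiting wave. Its non-limiting members form a connected dense subset which contains the laminar flow.
\item[(ii)] Every extreme wave in $\cC$ has a corner of $120^\circ$ at the crest: $\theta(\xi)\to\pm\pi/6$ as $\xi\to0^\pm$.
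\item[(iii)] Every touching wave in $\cC$ meets itself only on the vertical lines through the troughs, tangentially and strictly above the troughs.
\item[(iv)] On $\cC$, the quantities $Q$, $|m|$, $y_c$, $1/y_t$, $\sup|\nabla\psi|$ and $\|Z-\zeta\|_{C^{2/3}(\ov\Sigma)}$ are bounded in terms of $g$, $h$ and $\|\gamma\|_\infty$. Moreover, $\operatorname{ess\,inf}\gamma\le\Delta\psi\le\operatorname{ess\,sup}\gamma$.
\end{itemize}
\end{thm}

\begin{cor}\label{MC}
Assume that {\rm(a)} $\gamma\ge0$, or {\rm(b)} $\|\gamma\|_\infty\le M_0$, where $M_0>0$ is a constant depending only on $g$ and $h$. Then $\cC$ can be chosen to contain no touching wave. It therefore contains an extreme wave with a corner of $120^\circ$.
\end{cor}

The next theorem shows that $\cC$ can leave the class of flows with regular interfaces and Lipschitz velocity, which is the class used in \cite{MM14}.

\begin{thm}\label{MT2}
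Let $\gamma_2<0$ satisfy $\gamma_2^2h(h\coth h-1)>g$. There are $p_1<0$ and $\delta_0>0$ such that the following holds if $0<\delta<\delta_0$ and
\[
\gamma(p)=\gamma_2-\delta\ \text{ for }p<p_1,\qquad \gamma(p)=\gamma_2\ \text{ for }p>p_1 .
\]
The continuum $\cC$ constructed for Theorem \ref{MT} contains a non-limiting wave with a stagnation point $(\pi,y_0)\in\Omega$ on the interface $\{\psi=-p_1\}$. Near this point the interface consists of four $C^1$ arcs meeting at right angles. If $r$ is the distance to $(\pi,y_0)$, then
\[
\psi+p_1=\frac{\delta}{2\pi}\big((x-\pi)^2-(y-y_0)^2\big)\log\frac1r+o\Big(r^2\log\frac1r\Big)\qquad\text{as }r\to0 .
\]
\end{thm}

\begin{rem}
We do not claim that every bifurcating branch reaches a limiting wave, or that $\cC$ is a curve. A limiting wave may be both extreme and touching. The absence of surface tension is used to propagate the inequality $\psi_x\le 0$.
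\end{rem}

\section{A priori bounds for smooth waves}\label{S3}

We call a wave \emph{smooth} if it is not limiting, $\gamma$, $Z$ and $\Psi$ are $C^\infty$, and $\Delta\psi=\gamma(-\psi)$ everywhere. In Sections \ref{S3} and \ref{S4} we assume that $\|\gamma\|_\infty\le M$. The positive constants $C$ and $c$ depend only on $g$, $h$ and $M$.

By symmetry and injectivity, $Z$ maps the sides $\xi=0$ and $\xi=\pi$ of the rectangle $R:=(0,\pi)\times(-h,0)$ onto the vertical segments below the crest and the trough. We have $Z'>0$ on these sides, and $Z(R)=D$. Let $S_+:=Z((0,\pi))$. Since $Z-\zeta$ is periodic and holomorphic, $Y$ has mean $h$, so $y_t\le h\le y_c$.

\medskip
\paragraph{\bf The pressure and the direction of the flow}
Consider a smooth wave and put $\Pi:=P+gy$. By \eqref{Pr},
\[
\nabla\Pi=(\psi_x\psi_{yy}-\psi_y\psi_{xy},\ \psi_y\psi_{xx}-\psi_x\psi_{xy}),\qquad
\Delta\Pi=2\det D^2\psi\le M^2/2 .
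\]
Also $\Pi=gy$ on $S$ and $\Pi_y=0$ on the bed. Where $\nabla\psi\ne0$ we define $\theta$ by $\nabla\psi=-|\nabla\psi|(\sin\theta,\cos\theta)$. This agrees with the earlier definition on $S$, where the outer normal is $n=(\sin\theta,\cos\theta)$. A direct computation gives
\begin{equation}\label{E}
|\nabla\psi|^2\nabla\theta=(\Pi_y,-\Pi_x),
\end{equation}
and hence
\begin{equation}\label{TH}
\dv(|\nabla\psi|^2\nabla\theta)=0,\qquad q^2\p_n\theta=g\sin\theta\ \text{ on }S .
\end{equation}
Since $-\psi_x=|\nabla\psi|\sin\theta$, the function $V:=-\psi_x\circ Z$ solves
\begin{equation}\label{V}
\left\{\begin{array}{rcll}
-\Delta V-\gamma'(-\Psi)|Z'|^2V&=&0&\text{in }R,\\
V_\tau-\varrho V&=&0&\text{on }\tau=0,\\
V&=&0&\text{on the rest of }\p R,
\end{array}\right.
\end{equation}
where $\varrho:=|Z'|\,(q^{-1}\p_n|\nabla\psi|+gq^{-2}\cos\theta)$. The derivation of \eqref{V} does not use the monotonicity of the wave.

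For a wave we have $V\ge0$. By the strong maximum principle and Hopf's lemma, either $V\equiv0$ and the wave is laminar, or $V>0$ in $R$ and on its open upper side. In the second case $Y'<0$ on $(0,\pi)$ and $0<\theta<\pi$ in $D\cup S_+$. Each horizontal section of $D$ is then an interval starting at $x=0$. By the maximum principle, $|\arg Z'|\le\pi$ in $\Sigma$.

Up to the end of Lemma \ref{L:q}, all waves are smooth and not laminar. We set $\Lambda:=\sup|\nabla\psi|$, $k:=q(0)$ and $K:=q(\pi)$.

\begin{lemma}\label{L:P}
We have $P\ge-M^2(y_c^2-y^2)/4$ and
\[
|\nabla\psi|^2\le Q-2gy+(2M\Lambda+M^2y_c)(y_c-y),\qquad \Lambda\le\sqrt Q+3My_c .
\]
\end{lemma}
\begin{proof}
The function $P+M^2(y_c^2-y^2)/4$ is superharmonic and nonnegative on $S$. Its $y$-derivative on the bed is $-g$, so it has no minimum there. This proves the first claim. Integrating upwards to $S$ gives $|\Gamma(-\psi)|\le M|\psi|\le M\Lambda(y_c-y)$. The second claim now follows from \eqref{Pr}, and it implies the third.
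\end{proof}

\begin{lemma}\label{L:B}
We have $Q+|m|+y_c+1/y_t+\Lambda\le C$, and
\begin{equation}\label{GR}
|\nabla\psi|^2\le C(y_*-y)\qquad\text{in }\Omega .
\end{equation}
\end{lemma}
\begin{proof}
\emph{The trough.} Reflection across the bed extends $Z$ to a univalent map on $|\tau+h|<h$. On the bed, $Z'$ is positive and has mean $1$. By Koebe's distortion and one-quarter theorems \cite{Po}, the image contains a disc of radius $c$ about the point $\pi$. Hence $y_t\ge c$.

\emph{The crest.} Let $d:=y_c-y_t$. Then $2gd\le K^2$, and $\Lambda\le K+C(1+d)$ by Lemma \ref{L:P}. On the line $y=y_t$ we have $|\psi|\le\pi\Lambda$. The maximum principle in $\Omega\cap\{|x|<\pi,\ y>y_t\}$ gives
\[
|\psi|\le\tfrac12M(\pi^2-x^2)+2\pi\Lambda e^{-(y-y_t)/4}\cos(x/4).
\]
Assume that $d\ge8$. Let $\chi(y)\ge0$ be a cutoff equal to $1$ within distance $1$ of $y_t+d/2$ and supported within distance $2$. On the part of $S$ where $\chi\neq0$ we have $q^2\ge K^2-\frac32gd\ge K^2/4$. Green's formula therefore yields
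\[
K\le\int_{S_+}\chi q\,ds=\int_D(\psi\chi''-\chi\Delta\psi)\le C+C(K+1+d)e^{-d/16}.
\]
If $d$ is large this implies $K\le C$, and then $d\le K^2/2g\le C$. Thus $y_c\le C$ in all cases.

\emph{The head.} It remains to bound $k$. Suppose that $k$ is large, so that $\Lambda\le k+C\le2k$. Let $\phi$ be the periodic solution of $\Delta\phi=1_\Omega\Delta\psi$ in $0<y<y_c+1$ with zero boundary values. Then $|\nabla\phi|\le C_1$, with $C_1$ independent of $k$. The function
\[
G:=(\psi-\phi)_y+i(\psi-\phi)_x
\]
is holomorphic and periodic in $\Omega$ and real on the bed, so it extends by reflection. On $S$ we have $|G+qe^{i\theta}|\le C_1$, and $\theta$ is periodic. For $k>C_1$ the argument principle shows that $G$ has no zeros. Hence $|G|\ge k-C_1$, and $|\nabla\psi|\ge k/2$ in $\ov\Omega$ when $k$ is large.

It follows that $\theta$ is smooth on $\ov D$ and vanishes on $\p D\setminus S_+$. Poincar\'e's inequality on horizontal sections gives $\|\theta\|\le\pi\|\nabla\theta\|$ in $L^2(D)$. Consequently
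\[
k\int_{S_+}\theta^2ds\le-\int_D\dv(\theta^2\nabla\psi)\le2\Lambda\|\theta\|\|\nabla\theta\|+M\|\theta\|^2\le Ck\|\nabla\theta\|^2 .
\]
Testing \eqref{TH} with $\theta$, we find
\[
\tfrac14k^2\|\nabla\theta\|^2\le g\int_{S_+}\theta\sin\theta\,ds\le C\|\nabla\theta\|^2.
\]
Since $\theta\not\equiv0$, we get $k\le C$. The remaining claims follow from Lemma \ref{L:P}, $y_c\le y_*$ and $|m|\le\Lambda y_t$.
\end{proof}

\begin{lemma}\label{L:cone}
For all $z=x+iy\in\ov D$ we have $|z-iy_*|\le C(y_*-y)$.
\end{lemma}
\begin{proof}
Let $\varphi$ be Lipschitz and vanish near $\p D\setminus S_+$. Testing \eqref{TH} with $\varphi^2/\theta$ gives the stability inequality
\begin{equation}\label{ST}
g\int_{S_+}\frac{\sin\theta}{\theta}\varphi^2ds
=\int_D|\nabla\psi|^2\Big(\frac{2\varphi}{\theta}\nabla\theta\cdot\nabla\varphi-\frac{\varphi^2}{\theta^2}|\nabla\theta|^2\Big)
\le\int_D|\nabla\psi|^2|\nabla\varphi|^2 .
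\end{equation}
Fix $\xi_1\in(0,\pi]$, and put $r:=X(\xi_1)$ and $d:=y_*-Y(\xi_1)$. Let $0<\e<h/\pi$ and suppose that $d<\e r$. We take $\varphi=\chi_1(x/r)\chi_2(y_*-y)$. Here $\chi_1\in C_c^\infty(0,1)$ is fixed with $\int\chi_1^2=1$. The function $\chi_2(t)$ equals $1$ for $t\le d$, vanishes for $t\ge\e r$, and is affine in $\log t$ in between.

Since $\sin\theta/\theta\ge\max\{\cos\theta,0\}$ on $(0,\pi)$, the left side of \eqref{ST} is at least
\[
g\int_0^{\xi_1}\chi_1(X/r)^2X'\,d\xi=gr .
\]
By \eqref{GR}, the right side is at most $Cr\big(\e^2+1/\log(\e r/d)\big)$. Fixing $\e$ small, we obtain $r\le Cd$. This bound is trivial when $d\ge\e r$. Hence $x\le C(y_*-y)$ on $\ov{S_+}$, and therefore in all of $\ov D$.
\end{proof}

\section{Compactness up to stagnation}\label{S4}

\paragraph{\bf Estimates for the conformal map}
The quantity which stays regular as the crest approaches stagnation is
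\[
b:=-\Psi_\tau(\cdot,0)=q|Z'| .
\]

\begin{lemma}\label{L:b}
We have $b\ge c$ and $\|b\|_{C^{1/3}(\R)}+\|Z-\zeta\|_{C^{2/3}(\ov\Sigma)}\le C$.
\end{lemma}
\begin{proof}
Let $r_0:=\min\{1,h\}/2$ and $\xi_0\in\R$. For $r\le r_0$ consider the half-disc $\{\zeta\in\Sigma:|\zeta-\xi_0|<r\}$. Let $A(r)$ be the area of its image, and let $\omega(r)$ be the supremum of $|Z-Z(\xi_0)|$ on it. Then $A\le\pi\omega^2\le C$. The proof uses four facts.

First, for every interval $I$ of length at most $1$,
\begin{equation}\label{DI}
\operatorname{diam}Z(I)\le C\Big(\int_Ib\,d\xi\Big)^{2/3}.
\end{equation}
By symmetry it suffices to take $I\subset[0,\pi]$. There $w:=Z-iy_*$ lies in a quadrant, and $|w|\le Cq^2$ by Lemma \ref{L:cone}. So $|(w^{3/2})'|\le Cb$, which gives \eqref{DI}.

Second, let $\kappa>0$ and $N\ge1$. The Phragm\'en--Lindel\"of principle, applied to $(Z-Z(\xi_0))/(\zeta-\xi_0)^\kappa$, shows that
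\begin{equation}\label{PL}
|Z(\xi)-Z(\xi_0)|\le N|\xi-\xi_0|^\kappa\ \text{ for }|\xi-\xi_0|\le r_0
\quad\Longrightarrow\quad\omega(r)\le C_\kappa Nr^\kappa .
\end{equation}

Third, we use the vertical balance of forces. The field $T:=(-\psi_x\psi_y,\ \psi_x^2+P)$ is bounded by Lemma \ref{L:B}. It satisfies $\dv T=-g$ in $\Omega$ and $T\cdot n=0$ on $S$. Hence $A(r)\le C\ell(r)$, where $\ell(r)$ is the length of the image of the semicircle. By the Cauchy--Schwarz inequality, $\ell(r)^2\le\pi rA'(r)$. Thus $(1/A)'\le-c/r$, and
\begin{equation}\label{AR}
A(r)\le C/\log(r_0/r).
\end{equation}

Fourth, Green's representation of $\Psi$ gives
\begin{equation}\label{RE}
b(\xi)=\frac mh-\int_{\Sigma\cap\{|\re\zeta-\xi_0|<\pi\}}\cK(\xi,\zeta)\,\Delta\Psi(\zeta)\,dA,\qquad|\Delta\Psi|\le M|Z'|^2 .
\end{equation}
Here $\cK\ge0$ is the Poisson kernel of the periodic strip for its upper side. Its integral in $\xi$ over a period is at most $1$. For $|\xi-\xi_0|\le1$ and $j=0,1,2$, it satisfies $|\p_\xi^j\cK|\le C|\zeta-\xi|^{-1-j}$.

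\emph{Upper bounds.} Let $B:=\max\{1,\max b\}$. By \eqref{DI} and \eqref{PL}, $A(t)\le C(Bt)^{4/3}$. We use this bound for $t<\e/B$, the bound \eqref{AR} for $\e/B<t<t_0$, and $A\le C$ for $t>t_0$. Then \eqref{RE} gives
\[
b(\xi_0)\le C+C\int_0^{r_0}\frac{A(t)}{t^2}\,dt\le C+C\e^{1/3}B+\frac{CB}{\e\log(r_0/t_0)}+\frac C{t_0}.
\]
Choosing first $\e$ and then $t_0$ small, we obtain $B\le C$. Hence $\omega(r)\le Cr^{2/3}$ at every $\xi_0$. Cauchy's estimate gives $|Z'|\le C|\tau|^{-1/3}$, and so $Z-\zeta$ is bounded in $C^{2/3}$.

With $\e:=|\xi-\xi_0|$ small, we split the integral in \eqref{RE} at distance $2\e$ from $\xi_0$. Since $A(t)\le Ct^{4/3}$ at every centre, this gives $|b(\xi)-b(\xi_0)|\le C\e^{1/3}$.

\emph{The lower bound.} For $\e<r_0/2$, the mean of $\cK(\cdot,\zeta)$ over $(\xi_0-\e,\xi_0+\e)$ differs from $\cK(\xi_0,\zeta)$ by at most $Ct^{-1}\min\{1,\e^2/t^2\}$, where $t=|\zeta-\xi_0|$. Therefore
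\begin{equation}\label{AV}
\Big|\frac1{2\e}\int_{\xi_0-\e}^{\xi_0+\e}b\,d\xi-b(\xi_0)\Big|\le C\e^2+C\int_0^{r_0}\min\Big\{1,\frac{\e^2}{t^2}\Big\}\frac{\omega(t)^2}{t^2}\,dt .
\end{equation}
Suppose that $\min b\to0$ along a sequence of waves. Along a subsequence, $Q$, $Z$ and $b$ converge uniformly, and we denote the limits by the same letters. The limit $Z$ is univalent, \eqref{DI}, \eqref{PL} and \eqref{AV} remain true, and $b(\xi_0)=0$ for some $\xi_0$. Let $I(\e)$ be the integral of $b$ over $(\xi_0-\e,\xi_0+\e)$. By H\"older continuity, $I(\e)=O(\e^{4/3})$.

If $q(\xi_0)>0$, then $|Z(\xi_0\pm\e)-Z(\xi_0)|=O(I(\e))$. Applying \eqref{PL}, \eqref{AV} and \eqref{PL} in turn, we find
\[
\omega(t)=O(t^{4/3}),\qquad I(\e)=O(\e^{8/3}),\qquad\omega(t)=O(t^{8/3}).
\]
But Koebe's theorems, applied in a disc tangent to $\R$ at $\xi_0$, show that the distance from $Z(\xi_0-it)$ to the boundary of $Z(\Sigma)$ is at least a positive multiple of $t^2$. This is a contradiction.

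If $q(\xi_0)=0$, the same steps with \eqref{DI} give
\[
\omega(t)=O(t^{8/9}),\qquad I(\e)=O(\e^{16/9}),\qquad\omega(t)=O(t^{32/27}).
\]
In this case $Y(\xi_0)=y_c$. The maximum principle gives $\im Z\le y_c(\tau+h)/h$, whence $\omega(t)\ge y_ct/h$. This is again a contradiction.
\end{proof}

\begin{lemma}\label{L:q}
We have $y_*-Y(\xi)\ge c|\xi|^{2/3}$ for $|\xi|\le\pi$.
\end{lemma}
\begin{proof}
Let $\xi\in(0,\pi]$ and $d:=y_*-Y(\xi)$. We may assume that $d<h/2$. Choose a cutoff $\chi(y)\geq0$ with $\chi=1$ for $y\ge y_*-d$, $\chi=0$ for $y\le y_*-2d$, and $|\chi'|\le2/d$. By Lemma \ref{L:cone}, its support meets $D$ in a set of area at most $Cd^2$. Using Lemma \ref{L:b} and \eqref{GR}, we get
\[
c\xi\le\int_0^\xi b\,d\xi'\le\int_{S_+}\chi q\,ds=-\int_D(\chi'\psi_y+\chi\Delta\psi)\le Cd^{3/2}.\qedhere
\]
\end{proof}

\paragraph{\bf Passage to the limit}
We need a local form of Privalov's theorem. Let $\Phi$ be holomorphic in a half-disc and continuous up to the diameter. If $|\im\Phi|\le\pi$ and $\re\Phi$ is bounded in $C^{1/3}$ on the diameter, then $\Phi$ is bounded in $C^{1/3}$ on smaller closed half-discs. To see this, subtract the Schwarz integral of a cutoff of $\re\Phi$ and reflect the remainder.

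\begin{lemma}\label{L:C}
Let $W_n$ be smooth non-laminar waves with vorticity functions $\gamma_n$, where $\|\gamma_n\|_\infty\le M$ and $\Gamma_n\to\Gamma$ locally uniformly. Then a subsequence converges to a wave with vorticity function $\gamma=\Gamma'$. Near every point of $\ov\Sigma$ other than the crests of an extreme limit, $Z_n$ and $\Psi_n$ converge in $C^{1,1/4}$.
\end{lemma}
\begin{proof}
Since $|\nabla\Psi_n|\le C|Z_n'|\le C|\tau|^{-1/3}$, both $Z_n-\zeta$ and $\Psi_n$ are bounded in $C^{2/3}$. So a subsequence converges uniformly, and the limit $Z$ is univalent by Hurwitz's theorem. By Lemma \ref{L:q}, the limit $q$ is positive off $2\pi\Z$.

Near a point where $q>0$, the function $\log|Z_n'|=\log b_n-\log q_n$ is bounded in $C^{1/3}$ on $\R$, and $|\arg Z_n'|\le\pi$. Hence $\log Z_n'$ is bounded in $C^{1/3}$ up to the boundary. Then $\Delta\Psi_n$ is locally bounded, and $\Psi_n$ is locally bounded in $W^{2,r}$ for all $r<\infty$. The same holds at interior points and on the bed. This gives the stated convergence, (W1), (W3) and the boundary conditions. At an extreme crest, \eqref{GR} shows that $(\nabla\psi)\circ Z$ is continuous.

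Finally, $\psi_n\to\psi$ in $C^1_{\rm loc}(\Omega)$ and weakly in $W^{2,r}_{\rm loc}(\Omega)$. So the identity $\Delta\psi_n\nabla\psi_n=-\nabla(\Gamma_n(-\psi_n))$ passes to the limit. By the chain rule, $\Delta\psi=\gamma(-\psi)$ almost everywhere in $\{\nabla\psi\ne0\}$.
\end{proof}

Let $\cW_M$ be the closure of the set of smooth non-laminar waves with $\|\gamma\|_\infty\le M$. It is a compact metric space of waves. Its members inherit the estimates of Lemmas \ref{L:P}--\ref{L:q} and the local bounds in the last proof. We measure their size by
\begin{equation}\label{AM}
a(W):=\frac{2}{\pi\tanh h}\int_0^\pi\theta(\xi)\sin\xi\,d\xi .
\end{equation}
Since $0\le\theta\le\pi$ on $(0,\pi)$, the function $a$ is continuous, bounded and nonnegative on $\cW_M$. It vanishes only when $Z=\zeta+ih$.

\begin{lemma}\label{L:lim}
The limiting waves form a closed subset of $\cW_M$, and there is $a_0=a_0(g,h,M)>0$ such that $a>a_0$ on this subset. Every touching wave in $\cW_M$ has the property {\rm(iii)} of Theorem \ref{MT}.
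\end{lemma}
\begin{proof}
For a non-limiting wave, $Z$ is a $C^1$ embedding of $\ov\Sigma$. Convergence in $\cW_M$ to such a wave takes place in $C^1$, so the non-limiting waves form an open set. Waves with $a=0$ are not limiting, and $a_0$ exists by compactness.

The map $Z$ is injective on $[0,\pi]$. Indeed, if $Z(\xi_1)=Z(\xi_2)$, then $Y$ is constant between $\xi_1$ and $\xi_2$, and so $X'=Z'\ne0$ there, which is impossible. Since $0\le X\le\pi$ on $[0,\pi]$, a self-intersection requires $X(\xi_0)\in\{0,\pi\}$ for some $\xi_0\in(0,\pi)$. The segment $\{0\}\times(0,y_c)$ lies in $\Omega$, which contains no point of $S$. Thus $X(\xi_0)=\pi$. It follows that $X'(\xi_0)=0$ and $Y(\xi_0)>y_t$.
\end{proof}

\begin{lemma}\label{L:corner}
Every extreme wave in $\cW_M$ satisfies $\theta(\xi)\to\pi/6$ as $\xi\to0^+$.
\end{lemma}
\begin{proof}
Move the origin to the crest, so that $|\nabla\psi|^2=-2gy$ on $S$. Put $\rho:=|z|$ and $N:=x\psi_x+y\psi_y$. By \eqref{GR}, $|\nabla\psi|\le C\rho^{1/2}$ and $|\psi|\le C\rho^{3/2}$. The vector field
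\[
F:=\rho^{-3}\big[(|\nabla\psi|^2-2gy)(x,y)+(3\psi-2N)\nabla\psi\big]-\tfrac92\rho^{-5}\psi^2(x,y)
\]
satisfies $|F|\le C/\rho$, $F\cdot n=0$ on $S$ away from the crest, and
\[
\dv F=6\rho^{-5}\big(N-\tfrac32\psi\big)^2+\rho^{-3}(3\psi-2N)\Delta\psi .
\]
The last term is $O(\rho^{-3/2})$ and hence integrable. We test with radial cutoffs that vanish for $\rho<\e$, have gradient $O(1/\e)$ for $\e<\rho<2\e$, and are supported in a fixed small disc. Letting $\e\to0$, we obtain for some $\rho_0>0$
\begin{equation}\label{WE}
\int_{\Omega\cap\{\rho<\rho_0\}}\rho^{-5}\big(N-\tfrac32\psi\big)^2<\infty .
\end{equation}

Let $Z_\e(\zeta):=\e^{-2/3}Z(\e\zeta)$ and $\Psi_\e(\zeta):=\e^{-1}\Psi(\e\zeta)$. By Lemmas \ref{L:b} and \ref{L:q}, the maps $Z_\e$ are uniformly H\"older continuous. On the real axis,
\[
c|\xi|^{2/3}\le-\im Z_\e(\xi)\le C|\xi|^{2/3},\qquad|Z_\e'(\xi)|=b(\e\xi)\big(-2g\im Z_\e(\xi)\big)^{-1/2}.
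\]
As in Lemma \ref{L:C}, every sequence $\e\to0$ has a subsequence along which $Z_\e\to Z_0$ in $C^1_{\rm loc}(\{\tau\le0\}\setminus\{0\})$, with $Z_0$ univalent. Moreover, $|\Psi_\e|\le C|\zeta|$, $|\Delta\Psi_\e|\le M\e^{1/3}|Z_\e'|^2$, and $\Psi_\e=0$ on $\R$. Hence $\Psi_\e\to-b(0)\tau$ in the same topology, where $b(0)>0$.

The integral in \eqref{WE} is invariant under this scaling, and its part near the origin tends to zero. So $N=\frac32\psi$ for the limit, which means that $\im(Z_0/Z_0'-\frac32\zeta)=0$. The holomorphic function $Z_0/Z_0'-\frac32\zeta$ is thus a real constant. By symmetry it is imaginary on the imaginary axis, so it vanishes. Therefore $Z_0=-iA(i\zeta)^{2/3}$ with $A>0$, and $\theta(\e)=-\arg Z_\e'(1)\to\pi/6$. The subsequence was arbitrary, and the lemma follows.
\end{proof}

\section{The associated fixed point problem}\label{S5}

\paragraph{\bf The functional analytic setting}
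In this section $\gamma$ is smooth and bounded, $\alpha:=1/4$, and $\langle\cdot\rangle$ denotes the mean over a period. Let $\X$ be the space of triples
\[
u=(\lambda,\beta,\Psi)\in\R\times C^\alpha(\R)\times C^\alpha(\ov\Sigma)
\]
for which $\beta$ and $\Psi$ are even and $2\pi$-periodic in $\xi$, and $\langle\beta\rangle=0$. For $\beta=\sum_{n\ge1}\beta_n\cos n\xi$ we put
\[
L_\beta(\zeta):=\sum_{n\ge1}\beta_n\frac{\cos n(\zeta+ih)}{\cosh nh},\qquad
Z':=\frac{e^{L_\beta}}{\langle e^{L_\beta(\cdot-ih)}\rangle},\qquad Z(-ih):=0 .
\]
By Privalov's theorem, $Z-\zeta\in C^{1,\alpha}(\ov\Sigma)$. The map $Z$ has the symmetries in (W1), and $Z'\ne0$, but $Z$ need not be injective. Since $\theta=-\im L_\beta$, the quantity \eqref{AM} equals $\beta_1$.

Set $Q:=\lambda^2+2gh$ and $q:=(Q-2gY)^{1/2}$. Let $\wt\Psi\in C^{2,\alpha}(\ov\Sigma)$ be the unique periodic function that vanishes on $\tau=0$, is constant on $\tau=-h$, and satisfies
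\[
\Delta\wt\Psi=\gamma(-\Psi)|Z'|^2,\qquad\langle\wt b\rangle=\langle q|Z'|\rangle,\qquad\text{where }\wt b:=-\wt\Psi_\tau(\cdot,0).
\]
On the open subset of $\X$ where $\lambda>0$, $Q>2g\max Y$ and $\wt b>0$, we define
\[
\cT_{\gamma,a}(u):=\big(\lambda+a-\beta_1,\ \wt\beta,\ \wt\Psi\big),\qquad\wt\beta:=\log(\wt b/q)-\big\langle\log(\wt b/q)\big\rangle .
\]
Since $\wt\beta\in C^{1,\alpha}$, this map is continuous and locally compact.

At a fixed point, $\beta_1=a$, $\Psi=\wt\Psi$, and the quotient $\wt b/(q|Z'|)$ is constant. The condition on the means shows that the constant is $1$. Thus the fixed points are the solutions of \eqref{P}, written in conformal variables, with $\beta_1=a$. Each application of $\cT_{\gamma,a}$ gains a derivative. Hence fixed points are $C^\infty$, and convergence of fixed points in $\X$ implies convergence in $C^2$.

Conversely, a non-limiting wave in $\cW_M$ that satisfies $\Delta\psi=\gamma(-\psi)$ almost everywhere defines a fixed point, with $\lambda^2=\langle q^2\rangle$. It is therefore smooth. By Lemma \ref{L:C}, the two topologies agree on the set of these waves. For $a>0$, let $\cN(\gamma,a)$ be the set of smooth waves $W$ with vorticity function $\gamma$ and $a(W)=a$.

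\begin{lemma}\label{L:O}
Let $u\in\cN(\gamma,a)$. If $\gamma^*$ is close to $\gamma$ in $C^2_{\rm loc}(\R)$ and $a^*$ is close to $a$, then every fixed point $u^*$ of $\cT_{\gamma^*,a^*}$ close to $u$ belongs to $\cN(\gamma^*,a^*)$.
\end{lemma}
\begin{proof}
The map $Z^*$ is $C^1$-close to $Z$. It is therefore an embedding with $Y^*>0$, and only the monotonicity has to be checked.

Consider the self-adjoint operator defined by \eqref{V}. Its lowest eigenvalue is simple and has a positive eigenfunction. For $u$ this eigenvalue is $0$, because $V>0$. Hence the second eigenvalue is positive. By the min-max principle, the eigenvalues depend continuously on the two coefficients in the supremum norm. So the second eigenvalue is also positive for $u^*$. The function $V^*\not\equiv0$ lies in the kernel, and must therefore be a lowest eigenfunction. Being close to $V$, it is positive. This gives $\psi^*_x\le0$ in $D^*$ and $(Y^*)'\le0$ on $[0,\pi]$.
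\end{proof}

\paragraph{\bf The index}
A compact set of fixed points that is open in the set of all fixed points has an index. It is the Leray--Schauder degree of ${\rm id}-\cT_{\gamma,a}$ on a small neighbourhood of the set. Suppose that such sets depend on a parameter in a compact interval, and that their union is compact and open in the set of all solutions. Then the index does not depend on the parameter; see \cite{De}.

\begin{lemma}\label{L:CV}
Let $\gamma$ be constant, and let $\lambda_*$ be the positive root of $\lambda^2\coth h+\gamma\lambda=g$. For all small $a>0$, the set $\cN(\gamma,a)$ consists of a single wave $W_a$, which has index $\pm1$. The family $W_a$ extends smoothly to small $a\le0$. Here $W_0$ is laminar with surface speed $\lambda_*$, $W_{-a}$ is the translate of $W_a$ by half a period, and $\p_aY|_{a=0}=\tanh h\cos\xi$.
\end{lemma}
\begin{proof}
Now $\wt\Psi$ does not depend on $\Psi$, and the problem reduces to $\beta=\wt\beta(\lambda,\beta)$. Up to terms quadratic in $\beta$,
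\[
Y-h=\sum_{n\ge1}\beta_n\frac{\tanh nh}{n}\cos n\xi,\qquad q=\lambda-\frac g\lambda(Y-h),\qquad\wt b=\lambda-\gamma(Y-h).
\]
For the last formula, note that $\wt\Psi-\frac\gamma2(\im Z-h)^2$ is harmonic, constant on the bed, and quadratically small on $\tau=0$. Hence the linearization of $\beta-\wt\beta$ at $\beta=0$ multiplies $\cos n\xi$ by
\[
1-\varrho_0(\lambda)\frac{\tanh nh}{n},\qquad\varrho_0(\lambda):=\frac g{\lambda^2}-\frac\gamma\lambda .
\]
At $\lambda_*$ we have $\varrho_0=\coth h$, so the multiplier vanishes only for $n=1$. Also $\varrho_0'(\lambda_*)=-(g\lambda_*^{-2}+\coth h)/\lambda_*\ne0$.

By the Crandall--Rabinowitz theorem \cite{CR}, the solutions with $\beta\ne0$ near $(\lambda_*,0)$ form a smooth curve parametrized by $\beta_1=a$. Write $\beta=a(\cos\xi+\beta^\sharp)$ with $\beta^\sharp_1=0$. The derivative of $a^{-1}(\beta-\wt\beta)$ with respect to $(\lambda,\beta^\sharp)$ is invertible at $a=0$, and hence for small $a$. So these fixed points are nondegenerate for $a\neq0$ and have index $\pm1$. The symmetry follows from uniqueness.

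For the laminar flow with surface speed $\lambda$, problem \eqref{V} reads $\Delta V=0$, $V_\tau=\varrho_0(\lambda)V$. Its lowest eigenvalue vanishes exactly when $\lambda=\lambda_*$, the eigenfunction being $\sin\xi\sinh(\tau+h)$. The argument of Lemma \ref{L:O} shows that $V$ has one sign for the small solutions on the curve. By \eqref{AM}, it is positive when $a>0$. Thus $W_a\in\cN(\gamma,a)$.

Finally, take any sequence in $\cN(\gamma,a_n)$ with $a_n\to0$. A subsequence converges in $\X$ to a laminar flow. The lowest eigenvalue of \eqref{V} vanishes along the sequence, and hence in the limit. So the limit has $\lambda=\lambda_*$, and the subsequence eventually lies on the curve.
\end{proof}

\begin{lemma}\label{L:I}
If $\|\gamma\|_\infty\le M$ and $0<a\le a_0$, then $\cN(\gamma,a)$ has index $\pm1$.
\end{lemma}
\begin{proof}
Let $0<a_1<a_0$, and consider the sets $\cN(t\gamma,a)$ for $t\in[0,1]$ and $a\in[a_1,a_0]$. By Lemmas \ref{L:C} and \ref{L:lim}, their union, taken in the product of the parameter set and $\X$, is compact. By Lemma \ref{L:O}, it is open in the set of all solutions. So the index does not depend on $(t,a)$. For $t=0$ and small $a$ it is given by Lemma \ref{L:CV}.
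\end{proof}

\section{Proof of the main result}\label{S6}

We use two facts from topology \cite{Wh}. If no connected subset of a compact metric space meets both of two disjoint closed sets, then the space splits into two disjoint compact parts, one containing each set. If $B$ is a nonempty closed subset of a compact connected metric space, then the closure of each component of the complement of $B$ meets $B$.

\medskip
\paragraph{\bf Smooth vorticity functions}
Let $\gamma$ be smooth and $M:=\|\gamma\|_\infty$. Let $\mathcal S\subset\cW_M$ be the closure of $\bigcup_{a>0}\cN(\gamma,a)$. Its members satisfy $\Delta\psi=\gamma(-\psi)$ almost everywhere, so the non-limiting ones are smooth. Those with $a=0$ are laminar.

Suppose that no connected subset of $\mathcal S$ contains both a laminar flow and a limiting wave. Then $\mathcal S$ is the union of disjoint compact sets $\mathcal S_0$ and $\mathcal S_1$, where $\mathcal S_0$ contains all laminar members and no limiting one. On $\mathcal S_1$, the function $a$ has a positive lower bound. For small $a>0$ we therefore have $\cN(\gamma,a)\subset\mathcal S_0$.

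For each $a_1>0$, the set $\mathcal S_0\cap\{a\ge a_1\}$ is compact. By Lemma \ref{L:O}, it is open among the solutions with $a\ge a_1$. Hence the index of $\mathcal S_0\cap\cN(\gamma,a)$ is the same for all $a>0$. It is $\pm1$ for small $a$, by Lemma \ref{L:I}. It is $0$ for large $a$, because the set is then empty. This is a contradiction.

Thus a component of $\mathcal S$ contains a laminar flow and a limiting wave. Remove the limiting waves from it, take the component of the laminar flow, and let $\cC$ be its closure. This set satisfies (i).

\medskip
\paragraph{\bf Bounded vorticity functions}
Let $\gamma\in L^\infty(\R)$ and $M:=\|\gamma\|_\infty$, and let $\gamma_n$ be standard mollifications of $\gamma$. They take values between $\operatorname{ess\,inf}\gamma$ and $\operatorname{ess\,sup}\gamma$, and $\Gamma_n\to\Gamma$ locally uniformly. The continua $\cC_n$ just constructed all lie in the compact space $\cW_M$. A subsequence converges in the Hausdorff metric to a compact connected set $\cC'$.

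Each member of $\cC'$ is a limit of smooth non-laminar waves with vorticity functions $\gamma_n$. By Lemma \ref{L:C} it is a wave with vorticity function $\gamma$, and the bounds on $\Delta\psi$ pass to the weak limit. The laminar flows and the limiting waves form closed sets, so $\cC'$ contains one of each. We pass to a subcontinuum $\cC\subset\cC'$ satisfying (i), as above. Properties (ii)--(iv) follow from Lemmas \ref{L:corner}, \ref{L:lim}, \ref{L:B} and \ref{L:b}. This proves Theorem \ref{MT}.\qed

\medskip
\paragraph{\bf Waves of greatest height}
We now prove Corollary \ref{MC}, using the pressure as in \cite{Sp,CSV21}. Let $s$ denote arclength along a smooth part of $S_+$. By \eqref{E}, $\p_nP=q^2\theta_s-g\cos\theta$. Since $qq_s=g\sin\theta$, we obtain
\begin{equation}\label{HV}
(q\cos\theta)_s=-q^{-1}\sin\theta\,\p_nP .
\end{equation}
Thus $q\cos\theta$ is nondecreasing along $S_+$ whenever $P\ge0$ in $\Omega$. Note also that $X'(\pi)>0$. By Lemma \ref{L:lim}, a wave in $\cW_M$ with nondecreasing $X$ is therefore not touching.

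(a) Consider a smooth wave with $\gamma\ge0$ and $\psi_y<0$ in $\ov\Omega$, and put $\mu:=|\nabla\psi|^{-2}$. By \eqref{E}, $\dv(\mu\nabla\Pi)=0$, so $\Pi\le gy_c$ by the maximum principle. As $\Gamma(-\psi)\le0$, \eqref{Pr} gives $|\nabla\psi|\ge k$. The equation for $\Pi$ can also be written as
\[
\dv(\mu\nabla P)+2g\mu^2P_y=2g\mu^2\big(\gamma(-\psi)\psi_y-g\big)<0 .
\]
Since $P=0$ on $S$ and $P_y=-g$ on the bed, we have $P\ge0$. By \eqref{HV}, $\cos\theta\ge k/K$ on $S$. The maximum principle for \eqref{TH} extends this bound to $\ov D$. Hence $-\psi_y\ge k^2/K$ in $\ov\Omega$.

The condition $\psi_y<0$ in $\ov\Omega$ is therefore both open and closed among the non-limiting members of $\cC_n$. It holds for the laminar flow, because $\psi_{yy}\ge0$ there. By (i), $X$ is nondecreasing for all members of $\cC_n$, and hence for all members of $\cC$.

(b) Otherwise there are $M_n\to0$ and touching waves $W_n\in\cW_{M_n}$, with $X_n(\xi_n)=\pi$ for some $\xi_n\in(0,\pi)$. A subsequence converges to a wave with $\Delta\psi=0$. The convergence is in $C^1$ near $\xi=\pi$, so $X(\xi_0)=\pi$ for some $\xi_0<\pi$. The limit is $C^\infty$ away from the crests, by a local bootstrap in $|Z'|=b/q$. It satisfies $P\ge0$ by Lemma \ref{L:P}, and $q\cos\theta\to k\ge0$ as $\xi\to0$. By \eqref{HV}, $X$ is nondecreasing, which is a contradiction.\qed

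\medskip
\paragraph{\bf Corners on the vorticity interface}
It remains to prove Theorem \ref{MT2}. Put $M:=|\gamma_2|+1$, assume $\delta<1$, and define the continuous function
\[
\sigma(W):=\max_{-h\le\tau\le0}\Psi(\pi,\tau)\qquad\text{on }\cW_M .
\]
Let $W_a$ be the waves of Lemma \ref{L:CV} for the constant vorticity $\gamma_2$. The hypothesis on $\gamma_2$ is equivalent to $\lambda_*<|\gamma_2|h$. So the stream function $\lambda_*(h-y)+\frac12\gamma_2(h-y)^2$ of $W_0$ has a positive nondegenerate maximum at the height $y_1:=h-\lambda_*/|\gamma_2|\in(0,h)$.

The function $\p_a\psi|_{a=0}$ is harmonic and equals $\lambda_*\tanh h\cos x$ on $y=h$. It vanishes on the bed, because $m$ is even in $a$. It is thus equal to $\lambda_*\cos x\sinh y/\cosh h$. Hence $\sigma(W_a)$ is strictly decreasing for small $a$, and the maximum defining it is attained at a single interior point. Fix small numbers $0<a_1<a_*<a_2<a_0$, and put $p_1:=-\sigma(W_{a_*})$.

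The continuum $\cC$ contains waves with $a=0$ and with $a>a_0$. It therefore has a connected subset in $\{a_1\le a\le a_2\}$ joining $a=a_1$ to $a=a_2$. By compactness and the uniqueness in Lemma \ref{L:CV}, each member $W$ of this subset is close to $W_{a(W)}$, uniformly as $\delta\to0$. For small $\delta$, the function $\sigma+p_1$ thus changes sign on the subset. We obtain a non-limiting wave $W^\delta\in\cC$ with $\sigma(W^\delta)=-p_1$, and $W^\delta\to W_{a_*}$ as $\delta\to0$.

The maximum defining $\sigma(W^\delta)$ is attained at an interior point $(\pi,y_0)$, where $\nabla\psi=0$. We move the origin to this point, and put $w:=\psi+p_1$ and $E:=\{w>0\}$. Since $\Delta\psi\le\gamma_2<0$, the set $\{\nabla\psi=0\}$ has measure zero, and so does $\{w=0\}$. Hence
\[
\Delta w=\gamma_2-\delta1_E\ \text{ a.e.},\qquad w(0)=0,\qquad\nabla w(0)=0,
\]
and $w$ is even in $x$. In a small disc $B_\rho$ we write
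\[
w=\tfrac12\gamma_2y^2+H-\delta U,\qquad U(z):=\frac1{2\pi}\int_{E\cap B_\rho}\log|z-z'|\,dA',
\]
with $H$ harmonic. As $\delta\to0$, $H$ converges with all derivatives on $B_{\rho/2}$ to the corresponding function for $W_{a_*}$. For that wave, Hopf's lemma applied to $-\psi_x$ shows that $T_0:=\psi_{xx}/2$ is positive at the stagnation point. We choose first $\rho$ and then $\delta_0$ small. The constants in the $O$-terms below are then independent of both.

For $|z|=r\le\rho/2$, we split the integral for $\nabla U$ at $|z'|=2r$. Outside we use $\frac1{z-z'}+\frac1{z'}=-\frac z{z'^2}+O(r^2|z'|^{-3})$. This gives
\begin{equation}\label{EX}
\nabla w=(0,\gamma_2y)+2T(r)(x,-y)+O\big((\delta+r)r\big),
\end{equation}
where
\[
T(r):=\tfrac12H_{xx}(0)+\frac\delta{4\pi}\int_{E\cap(B_\rho\setminus B_r)}\frac{dA'}{z'^2}.
\]
The integral is real by symmetry. In polar coordinates $(r,\varphi)$,
\begin{equation}\label{OD}
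-rT'(r)=\frac\delta{4\pi}\int_{\{\varphi\,:\,re^{i\varphi}\in E\}}\cos2\varphi\,d\varphi .
\end{equation}
In particular $|rT'|\le\delta$. Integrating \eqref{EX} along rays, we find
\begin{equation}\label{EX2}
r^{-2}w=T(r)\cos2\varphi+\tfrac12\gamma_2\sin^2\varphi+O(\delta+r).
\end{equation}

We have $T(\rho/2)>T_0/2$. As long as $T(r)\ge T_0/2$, \eqref{EX2} shows that $w<0$ where $\cos2\varphi\le0$, and that $w>0$ on arcs of fixed angular size about $\varphi=0$ and $\varphi=\pi$. By \eqref{OD}, $-rT'(r)$ is then at least a fixed positive multiple of $\delta$. So the inequality $T\ge T_0/2$ persists as $r$ decreases, and $T(r)\to\infty$ as $r\to0$.

By \eqref{EX2}, the set of angles in \eqref{OD} now converges to $\{\cos2\varphi>0\}$, and the integral tends to $2$. Thus
\[
T(r)=\Big(\frac{\delta}{2\pi}+o(1)\Big)\log\frac1r ,
\]
which gives the stated expansion of $\psi$. Finally, \eqref{EX} and \eqref{EX2} show that $w$ has exactly four zeros on each small circle, that they are simple, and that they approach the diagonals. By the implicit function theorem they form four arcs. By \eqref{EX}, the tangents of these arcs converge to the diagonals $y=\pm x$. This proves Theorem \ref{MT2}.\qed

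\end{document}
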